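\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\bk}{\mathbf k}
\newcommand{\bp}{\mathbf p}
\newcommand{\bq}{\mathbf q}
\newcommand{\bn}{\mathbf n}
\newcommand{\cF}{\mathcal F}
\newcommand{\cB}{\mathcal B}
\newcommand{\cL}{\mathcal L}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fb}{\mathfrak b}
\newcommand{\la}{\lambda}
\newcommand{\ve}{\varepsilon}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}

\begin{document}
\title{The Kohn--Luttinger Instability\\ of the Two--Dimensional Hubbard Model}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent
We consider the two--dimensional Hubbard model with a weak repulsion $U$ and a strictly convex Fermi surface, which is kept fixed by a counterterm. Earlier constructions require $U\log\beta$ to be small. We control the model non--perturbatively at inverse temperature $\beta=e^{t/U^2}$, for every $t$ below the value $t_c$ predicted by the theory of Kohn and Luttinger. We determine the asymptotics of the pair susceptibilities as $U\to0$; the limit has a pole at $t_c$ whenever $t_c$ is finite. Umklapp scattering is included. For nearest--neighbour hopping near the Van Hove filling $\mu=0$, we prove that $t_c\sim2\pi^6|\log|\mu||^{-3}$ and that the pole occurs only in the $d_{x^2-y^2}$ channel.
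\end{abstract}

\tableofcontents

\section{Introduction}

In this paper, we prove that a weak on--site repulsion produces a pairing instability in the two--dimensional Hubbard model. Our main example is the band function
\begin{equation}\label{hub}
e(\bk)=-\cos k_1-\cos k_2+\vartheta(1+\cos k_1\cos k_2)-\mu ,\qquad 0\le\vartheta<1 .
\end{equation}
At $\mu=0$ its Fermi surface contains Van Hove points. Feldman and Salmhofer \cite{FS} studied the self--energy there to all orders in perturbation theory, and compared the sizes of the low--order terms that could drive an instability. The question behind this comparison is whether the repulsive model near that filling is unstable towards superconductivity, at which temperature, and with which symmetry.

There is a precise prediction for fixed $\mu\ne0$ and small coupling $U>0$. Kohn and Luttinger \cite{KL} observed that the second order correction to a repulsive interaction can be attractive in some pairing channel. This should cause an instability at $\log\beta\approx t_c/U^2$, where $\beta=1/T$ is the inverse temperature. Raghu, Kivelson and Scalapino \cite{RKS} derived a formula for $t_c$ from a truncated renormalization group flow and evaluated it numerically. They found $d$--wave pairing near half filling.

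The non--perturbative constructions stop far above this temperature. Disertori and Rivasseau \cite{DR} treated the circular Fermi surface, and Benfatto, Giuliani and Mastropietro \cite{BGM} the Hubbard model far enough from half filling. Both work in the domain $|U|\log\beta\ll1$ proposed in \cite{S}, in which pairing correlations are small corrections. The constructions at Van Hove fillings \cite{AMR,RW} need $|U|\log^2\beta\ll1$. Feldman, Kn\"orrer and Trubowitz \cite{FKT} reach zero temperature, for asymmetric Fermi surfaces on which pairing is suppressed. The Cooper flow was analyzed perturbatively in \cite{FT}, and an attractive channel of a repulsive model was found at third order in \cite{FKST}. The preprint \cite{MU} addresses the ground state of a continuum model with an attractive interaction.

We show that the prediction is correct in the following sense. For every $t<t_c$, we control the Gibbs state at $\beta=e^{t/U^2}$ without truncation, and compute the limit $U\to0$ of its pair susceptibilities, divided by $\log\beta$. The limit diverges as $t\uparrow t_c$ if $t_c<\infty$. For $\vartheta=0$ and small $\mu\neq 0$, we prove that $t_c$ is finite and that the divergence has $d$--wave symmetry. As in \cite{FST1,FKT,FS}, the Fermi surface of the interacting system is prescribed by means of a counterterm. We do not prove long--range order.

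Several tools are taken from earlier work. Sectors were introduced in \cite{FMRT}. The improved bounds for graphs other than ladders go back to \cite{FT,FST1}, and their formulation by norms with one, three or five fixed sectors is from \cite{FKT} and its companion papers. The division of the flow into two stages follows \cite{RKS}. The additional arguments needed here are described in Section \ref{heur}.

\section{Main Results}

\subsection{Hypotheses on the dispersion relation}

Let $\cB=\R^2/2\pi\Z^2$ and $\cF=\{\bk\in\cB: e(\bk)=0\}$.
\begin{itemize}
\item[\bf H1] $e$ is real, even and $C^\infty$.
\item[\bf H2] $\cF$ is a single closed curve, on which neither $\nabla e$ nor the curvature vanishes.
\end{itemize}
For \eqref{hub}, this holds if $0<\mu<2+2\vartheta$, and also if $\vartheta=0$ and $-2<\mu<0$. Umklapp scattering is not restricted.

We equip $\cF$ with the measure $d\sigma=(2\pi)^{-2}|\nabla e|^{-1}ds$. Let
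\[
\Pi(\bq)=\int_\cB\frac{d^2\bp}{(2\pi)^2}\,
\frac{1\big(e(\bp)e(\bp+\bq)<0\big)}{|e(\bp)|+|e(\bp+\bq)|}
\]
be the static particle--hole bubble. Let $W$ be the operator on $L^2(\cF,d\sigma)$ with kernel $\Pi(\bk+\bk')$. It is Hilbert--Schmidt, by the proof of Lemma \ref{initial}. With $P$ the projection orthogonal to the constants, set
\[
\gamma=-\inf{\rm spec}(PWP)\ge0,\qquad t_c=1/\gamma\in(0,\infty].
\]

\subsection{Main theorems}

On the lattice $(\Z/L\Z)^2$, with $L$ even, consider the Gibbs state of
\[
H=\sum_{\bk}\big(e(\bk)+K(\bk)-U\rho\big)(c^*_{\bk\uparrow}c_{\bk\uparrow}+c^*_{\bk\downarrow}c_{\bk\downarrow})
+U\sum_{\mathbf x}n_{\mathbf x\uparrow}n_{\mathbf x\downarrow}.
\]
Here $U\rho$ is the Hartree shift of the chemical potential and $K$ is the counterterm. For a smooth real function $f$ on $\cB$, the pair susceptibility is
\[
\chi_f=\frac1{L^2}\int_0^\beta\big\langle e^{\tau H}\Delta_fe^{-\tau H}\Delta_f^*\big\rangle\,d\tau,
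\qquad \Delta_f=\sum_\bk f(\bk)c_{-\bk\downarrow}c_{\bk\uparrow}.
\]
Without interaction, $\chi_f\sim\langle f,f\rangle\log\beta$, with the scalar product of $L^2(\cF,d\sigma)$.

\begin{theorem}\label{main}
Assume {\bf H1} and {\bf H2}, and fix $0<t<t_c$. Let $U>0$ be small enough, $\beta=e^{t/U^2}$ and $L\ge\beta^2$. There are a real number $\rho$ and a real function $K$, with the lattice symmetries of $e$ and with $\sup|K|\le{\rm const}\,U^2$, such that the following hold uniformly in $L$.
\begin{enumerate}
\item For $\omega=\pm\pi T$ and $|e(\bk)|\le\pi T$, the two--point function is
$(1+O(U^{3/2}))/(i\omega-e(\bk))$.
\item For every $f$,
\begin{equation}\label{result}
\lim_{U\to0}\frac{\chi_f}{\log\beta}=\big\langle Pf,(1+tPWP)^{-1}Pf\big\rangle .
\end{equation}
\end{enumerate}
For $U<0$, $\beta=e^{t/|U|}$ and $0<t<1/\sigma(\cF)$, the same holds with $|U|$ in the error bounds and with the limit
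$\langle f,f\rangle+t\langle1,f\rangle^2/(1-t\sigma(\cF))$.
\end{theorem}

Thus we also reach the BCS value of the exponent in the attractive case. The second theorem identifies the instability of the repulsive model near the Van Hove filling.

\begin{theorem}\label{dwave}
Let $e(\bk)=-\cos k_1-\cos k_2-\mu$. As $\mu\to0$,
\[
\gamma=\frac{1+o(1)}{2\pi^6}\,\big|\log|\mu|\big|^3 .
\]
For small $\mu\ne0$, the eigenvalue $-\gamma$ is simple and its eigenfunction has the symmetry of $\cos k_1-\cos k_2$. For $f=\cos k_1-\cos k_2$, the right side of \eqref{result} diverges like a positive multiple of $(t_c-t)^{-1}$ as $t\uparrow t_c$. For $f$ in any other irreducible representation of the point group, it stays bounded.
\end{theorem}

The logarithmic enhancement of $\gamma$ is known in the physics literature; see the review \cite{KVMK}.

\subsection{Heuristic explanation of the proof}\label{heur}

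To second order, the amplitude for scattering of a Cooper pair is $\Gamma=U|1\rangle\langle1|+U^2W$. Summing ladders gives $\chi_f/\log\beta\approx\langle f,(1+\Gamma\log\beta)^{-1}f\rangle$. Since $U\log\beta\to\infty$, the first term of $\Gamma$ projects out the constants. This suggests \eqref{result}.

There are two obstacles to a proof. First, there are about $U^{-2}$ scales, and a norm estimate of the quartic flow loses a factor $1+O(U)$ on each. We never use such an estimate for the quartic kernel itself. We use it only for the variation of that kernel within a sector. At scale $j$, this variation is created by terms of size $e^{-cj^{3/4}}$, so a loss $e^{O(U)j}$ does no harm. The norm of the kernel is then determined by its values on the Fermi surface, and their flow can be solved.

Second, because of Umklapp scattering, sector counting does not make the six--legged kernel irrelevant. We show that the configurations responsible for this are produced at a rate of only about $U^3$ per scale.

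\section{Fermi Surface}

We write $a\lesssim b$ for $a\le Cb$. Constants may depend on $e,f,t$ and the scale parameter $M$ below, but not on $U$, $L$ or the scale.

The curve $\cF$ lifts to a convex curve in $\R^2$, whose translates by $2\pi\Z^2$ bound disjoint regions. It is symmetric about a point of $\pi\Z^2$. Since $L$ is even, we may shift all momenta so that this point is $0$. We parametrize the lift by the angle of its normal, so $\bk(\theta+\pi)=-\bk(\theta)$. For $\bq\in\cB$, $|\bq|$ is the distance to $0$ in $\cB$.

\subsection{Length of overlap estimates}

\begin{lemma}\label{geo}
\begin{enumerate}
\item[(i)] For $\bq\ne0$, the set $\{\theta:|e(\bk(\theta)-\bq)|\le\delta\}$ has length $\lesssim(\delta/|\bq|)^{1/2}$.
\item[(ii)] Let $\bk_1,\dots,\bk_4\in\cF$ with $|\sum\bk_a|\le\delta$ in $\R^2$. Then the two smallest of $|\bk_1+\bk_2|$, $|\bk_1+\bk_3|$, $|\bk_2+\bk_3|$ have product $\lesssim\delta$.
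\item[(iii)] Let $\bp\in\cF+\bn$ with $0\ne\bn\in2\pi\Z^2$. The set of $(\theta_1,\theta_2,\theta_3)$ with $|\sum\bk(\theta_a)-\bp|\le\delta$ in $\R^2$ has volume $\lesssim\delta^2$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Let $h_\bq(\theta)=e(\bk(\theta)-\bq)/|\bq|$. In polar coordinates this extends smoothly to $\bq=0$, where it becomes $-\hat\bq\cdot\nabla e(\bk(\theta))$ and has two simple zeros. For $\bq\ne0$, a double zero is a tangency, so $\bk(\theta)-\bq=-\bk(\theta)$ in $\cB$. There $|\bq|h_\bq''=-2\nabla e\cdot\bk''\ne0$. By compactness, $|h_\bq|+|h_\bq'|+|h_\bq''|$ is bounded below. On an interval where $|h^{(n)}|\ge c$, the set $\{|h|\le\delta\}$ has length $O(\delta^{1/n})$ \cite[Lemma A.1]{FS}. This gives (i).

(ii) A strictly convex curve meets a nontrivial translate in at most two points. So for $\delta=0$ one of the three sums vanishes. By compactness, we may therefore assume that the smallest one, say $\bq=\bk_1+\bk_2$, is small and nonzero. Then $h_{-\bq}$ has exactly two zeros, and they are uniformly simple. They are at $-\bk_1$ and $-\bk_2$. As $e(\bk_3+\bq)=O(\delta)$, the point $\bk_3$ is within $O(\delta/|\bq|)$ of one of them.

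(iii) The map $\sum\bk(\theta_a)$ is a submersion unless the three angles agree modulo $\pi$. Because $\bp$ has positive distance from $\cF$, only the critical points $\theta_1=\theta_2=\theta_3$ matter. Near one of them, write $\cF$ as the graph of a uniformly convex function $y(x)$. The sum $x_1+x_2+x_3$ is confined to an interval of length $O(\delta)$. When it is fixed, $\sum y(x_a)$ is a uniformly convex function of two variables. Polar coordinates about its minimum show that it lies in a given interval of length $O(\delta)$ on a set of area $O(\delta)$.
\end{proof}

\subsection{Sector counting}

Let $M$ be a large integer and $l_j=M^{-j}$. For $j\ge1$ set
\[
\Omega_j=\{k=(\omega,\bk):|\omega|\le2l_j^2,\ |e(\bk)|\le2l_j^2\}.
\]
The angle of $k\in\Omega_j$ is that of the nearest point of $\cF$. A \emph{sector} of scale $j$ is the part of $\Omega_j$ with angle in an arc $[(n-1)\pi l_j,(n+1)\pi l_j]$, $n\in\Z$. At scale $0$, the only sector is the whole momentum space $\Omega_0$. For each sector and each earlier scale, we choose a parent sector containing it. We often write $l$ for $l_j$.

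A \emph{tuple} $s=(s_1,\dots,s_m)$ is a sequence of sectors that contain momenta with sum zero in $\R\times\cB$. We also write $s$ for the set of all such $(k_1,\dots,k_m)$. For $j\ge1$, their projections to $\cF$ add up to $\bn+O(l^2)$ with $\bn\in2\pi\Z^2$. The tuple is \emph{Umklapp} if $\bn\ne0$. For $m=4$, the three sums in Lemma \ref{geo}(ii) are the \emph{transfers} $\bq_1,\bq_2,\bq_3$. The transfers of a tuple are evaluated at the centres of its sectors.

\begin{lemma}\label{four}
Let $j\ge1$ and $m=4$. A tuple that is not Umklapp consists of two pairs of sectors, each antipodal up to $O(l)$. The transfers of Umklapp tuples are bounded away from zero. For fixed $s_1$ there are $O(1/l)$ tuples. If $\varphi\ge l$ is small, $O(\varphi/l)$ of them have two transfers of size at most $\varphi$.
\end{lemma}

\begin{proof}
The first statement is Lemma \ref{geo}(ii) with $\delta=O(l^2)$. If $\bk_1+\bk_2$ is small in $\cB$, it is small in $\R^2$, because the translates of $\cF$ are disjoint. The same then holds for $\bk_3+\bk_4$, so $\bn=0$. Lemma \ref{geo}(iii), with $\delta=O(l)$, bounds the number of Umklapp tuples by $O(l^2/l^3)$. Finally, if two transfers are at most $\varphi$, all four angles agree modulo $\pi$ up to $O(\varphi)$.
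\end{proof}

For small $\varphi$, call a $6$--tuple \emph{degenerate} if the central angles of $s_2,\dots,s_6$ differ pairwise by at most $\varphi$ modulo $\pi$.

\begin{lemma}\label{six}
Let $l_i\ll\varphi\ll1$ and $j>i$.
\begin{enumerate}
\item[(i)] A nondegenerate tuple of scale $i$ is the parent of $O((l_i/l_j)^3\varphi^{-2})$ tuples of scale $j$ with given first sector.
\item[(ii)] Given $s_1$, there are $O(1)$ angles $\theta_0$ with the following property. In any degenerate tuple, $s_2,\dots,s_6$ all lie within $O(\varphi)$ of one such $\theta_0$ modulo $\pi$.
\item[(iii)] Join two four--legged vertices by one line. Assign a tuple of scale $i$ to each vertex, with sectors antipodal up to $O(l_i)$ at the ends of the line. Given $s_1$, there are $O(\varphi^{1/2}l_i^{-2})$ assignments whose six external sectors are as in (ii).
\end{enumerate}
\end{lemma}

\begin{proof}
Chords are parallel to tangents. Hence, if all tangents of one arc make an angle at least $\psi$ with all tangents of another,
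\begin{equation}\label{trans}
|\delta\bk+\delta\bk'|\gtrsim\psi\,(|\delta\bk|+|\delta\bk'|)
\end{equation}
for displacements within these arcs. So if $\bk+\bk'$ is known up to $O(l)$, there are $O(\psi^{-2})$ choices for the two sectors. For (i), choose the sectors of three legs freely and apply this to the remaining two, which we can take at an angle $\gtrsim\varphi$.

In (ii), momentum conservation gives $\bk_1+n\bk(\theta_0)=\bn+O(\varphi)$ with $n$ odd and $|n|\le5$. This determines $\theta_0$ up to $O(\varphi)$ and finitely many choices.

In (iii), write $l=l_i$. Count first at the vertex carrying $s_1$ and then at the other. Each count is $O(1/l)$. It is $O(\varphi/l)$ if the vertex is not Umklapp, because the antipodal pair that is not yet fixed contains a leg near $\theta_0$ modulo $\pi$. So let both vertices be Umklapp. If the line is at an angle at least $\varphi^{1/4}$ from $\theta_0$ modulo $\pi$, then \eqref{trans} bounds the first count by $O(\varphi l^{-1}\varphi^{-1/2})$.

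Otherwise all four momenta at the second vertex are near $\pm\bk(\theta_0)$. No nonzero $\bn$ lies on $2\cF$, so their signs agree, and for small $\varphi$ we must have $\bk_*=\bn/4\in\cF$. Take the component of $\sum(\bk_a-\bk_*)=O(l^2)$ normal to $\cF$ at $\bk_*$. Strict convexity gives $\bk_a-\bk_*=O(l)$ for all $a$, so the second count is $O(1)$.
\end{proof}

\section{The Scale Flow}

Set $\la=|U|$. We use the parameters
\[
\ve=\la^{0.9},\quad\ve_4=\la^{0.99},\quad\nu=\la^{1.6},\quad
\varphi=e^{-|\log\la|^2},\quad j_0=\lceil|\log\la|^4\rceil,
\]
and $\nu_j=\min\{\la^{1.7},\la^{-4}e^{-j^{3/4}}\}$. For small $\la$, $\sum\nu_j\le\nu$. A quantity is \emph{negligible} if it is $O(\la^N)$ for every $N$.

From now on $\omega\in\pi T(2\Z+1)$, $\bk\in\frac{2\pi}L\Z^2$ and $\int_k=TL^{-2}\sum_{\omega,\bk}$. Let $J$ be the largest integer with $\pi T\le2l_J^2$. Then $2J\log M=\log\beta+O(1)$, so $j_0\ll J\lesssim\la^{-2}$. Let $u$ be smooth and decreasing, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. Set $u_0=1$ and $u_j=u(|i\omega-e|/l_j^2)$. Then $u_j$ is supported in $\Omega_j$ and equals $1$ on $\Omega_{j+1}$, and $u_{J+1}=0$.

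We use the usual Grassmann representation. To generate $\chi_f$, we add fields $\eta,\bar\eta$ with zero covariance and take the quartic interaction
\begin{equation}\label{bare}
V_4^0=\int_x\Big(U\bar\psi_\uparrow\bar\psi_\downarrow\psi_\downarrow\psi_\uparrow
+g\,\bar\eta_\uparrow\bar\eta_\downarrow\Delta_f+g\,\bar\Delta_f\,\eta_\downarrow\eta_\uparrow\Big)(x).
\end{equation}
Here $\Delta_f(x)$ is the density of $\Delta_f$, and $g=\la^2$ for $U>0$, $g=\la$ for $U<0$. Once $\psi$ has been integrated out, the $\bar\eta\bar\eta\eta\eta$ amplitude at total momentum zero is $-g^2\chi_f$.

We reverse the momenta of the barred fields. An interaction $V$ is then a sequence of antisymmetric kernels $V_m(k_1,\dots,k_m)$, $m$ even, defined on $\sum k_a=0$. Their discrete indices are suppressed, and are summed over in all norms.

\subsection{Norms}

For $x\in(\R\times\Z^2)^m$, with diameters $d_0$ in time and $d_1$ in space, let
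\[
w_j(x)=(1+l_j^2d_0)(1+l_j^2d_1)^{1/4}.
\]
For a kernel $F$ on a set $X$ of momenta, define
\[
\|F\|_{j,X}=\inf\Big\{\int w_j\,d|\fm|\ :\ F(k)=\int e^{i\sum k_a\cdot x_a}d\fm(x)\text{ on }X\Big\},
\]
where $\fm$ runs over complex measures. A function of one momentum is treated as a two--legged kernel. We use three properties.
\begin{itemize}
\item[$\circ$] The norm does not increase when $X$ shrinks or $j$ grows. No constant is lost here.
\item[$\circ$] The weight is submultiplicative when configurations are joined at a point.
\item[$\circ$] A compactly supported smooth function of $\omega/l^2$, $e/l^2$ and $(\theta-\theta_0)/l$ has norm $O(1)$. Indeed, it is supported in a box with sides $O(l^2),O(l^2),O(l)$, and has bounded derivatives after this box is scaled to unit size.
\end{itemize}
Choose such functions $\zeta_s\ge0$, indexed by the sectors of scale $j$. On $\Omega_j$ we require that they depend only on the angle, add up to $1$, and are supported in the middle three quarters of their arcs. Their norms are bounded independently of $M$. At scale $0$ take $\zeta=1$.

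For $p\in\{1,3,5\}$ and $p<m$, set
\[
|V_m|_{j,p}=l_j^{(3m-p-9)/2}\max_{s_1,\dots,s_p}\ \sum_{s_{p+1},\dots,s_m}\|V_m\|_{j,s}.
\]
For $p>m$ set $|V_m|_{j,p}=0$. Note that $|V_4|_{j,3}$ is comparable to $\max_s\|V_4\|_{j,s}$.

Let $i<j$ and $r=l_i/l_j$. A tuple of scale $i$ is the parent of at most $C_0^mr^{m-p-1}$ tuples of scale $j$ with $p$ given sectors, because momentum conservation leaves $O(m)$ choices for the last sector. Hence, with $C_0$ independent of $M$,
\begin{equation}\label{refine}
|V_m|_{j,p}\le C_0^m\,r^{(7-m-p)/2}\,|V_m|_{i,p}.
\end{equation}

\begin{lemma}\label{freeze}
Let $l_j^2\le\delta\le l_i^2$. Let $q$ be $k_1+k_2$, or $k_1$ minus a constant, and suppose that $|q|\le\delta$ on $X$. Let $y$ be the difference of two of the $x_a$. Then
\[
\Big\|\int e^{i\sum k_a\cdot x_a}(e^{-iq\cdot y}-1)\,d\fm\Big\|_{j,X}\lesssim(\delta/l_i^2)^{1/4}\int w_i\,d|\fm| .
\]
\end{lemma}

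\begin{proof}
Insert a smooth function of $q/\delta$ that equals $1$ on $X$, and Fourier transform in $q$. Let $d=\max\{d_0,d_1\}$. If $\delta d\le1$, the integrand has norm $O(\delta d)$. Otherwise it has norm $O(w_j(x))$. In both cases this is $\lesssim(\delta/l_i^2)^{1/4}w_i(x)$.
\end{proof}

\subsection{The counterterm}

Call $S=(S_1,\dots,S_J)$ \emph{admissible} if each $S_i$ is a spin--independent function on $\Omega_i$ that has the lattice symmetries of $e$ and obeys
\[
S_i(-\omega,\bk)=\overline{S_i(\omega,\bk)},\qquad|S_i|_{i,1}\le\nu_i .
\]
The admissible $S$ form a compact convex set of finite dimension. At a fixed point, $S_i$ will be the quadratic term produced in step $i-1$. Define
\begin{gather*}
K_i=-u(|e|/l_i^2)\,{\rm Re}\,S_i(\pi T,\bk),\qquad K=\sum_iK_i,\qquad \hat S_i=S_i+K_i,\\
\Sigma=\sum_iu_{i+1}\hat S_i,\qquad G=(i\omega-e-\Sigma)^{-1},\qquad D_j=u_jG,\qquad C_j=D_j-D_{j+1},\\
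Q_j=K+\sum_{i\le j}(S_i-u_{i+1}\hat S_i)\quad\text{on }\Omega_j .
\end{gather*}

\begin{lemma}\label{lines}
For admissible $S$ we have $|\Sigma|\lesssim\nu|\omega|$ and $|Q_j|_{j,1}\lesssim\nu_j$. Moreover
\begin{equation}\label{line}
\|\zeta_sC_j\|_{j,\Omega_0}\lesssim l_j^{-2}\quad(j\ge0),\qquad\int_k\zeta_s|D_j|\lesssim l_j^3\quad(j\ge1).
\end{equation}
\end{lemma}

\begin{proof}
Represent $S_i$ on a sector by a measure with $\int w_i\,d|\fm|\lesssim\nu_il_i^2$. On $\Omega_{i+1}$,
\[
\hat S_i=\int e^{i\bk\cdot\mathbf x}\big(e^{i\omega x_0}-\cos\pi Tx_0\big)d\fm .
\]
The bracket is $O(|\omega x_0|)$, which gives the bound on $\Sigma$, and with it the second bound of \eqref{line}. On $\Omega_j$, $j>i$, the bracket has norm $O(l_j^2|x_0|)$. This follows from Taylor's formula if $l_j^2|x_0|\le1$, and from the triangle inequality otherwise. Only the terms $i\le j$ of $\Sigma$ matter on the support of $C_j$, so $\Sigma$ has norm $O(\nu l_j^2)$ there on each sector. A Neumann series gives the first bound of \eqref{line} for $j\ge1$. For $j=0$, $C_0=(1-u_1)/(i\omega-e)$ is the Fourier transform of a bounded, rapidly decreasing function.

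Let $i>j$. On a sector of scale $j$, $K_i$ is a sum of $O(l_j/l_i)$ pieces, one for each sector of scale $i$. They are local in time, and then $w_j\le(l_j/l_i)^{1/2}w_i$. Thus
\begin{equation}\label{Kbound}
|K_i|_{j,1}\lesssim(l_i/l_j)^{1/2}|S_i|_{i,1}.
\end{equation}
Finally, $Q_j=\sum_{i>j}K_i+\sum_{i\le j}(1-u_{i+1})\hat S_i$, and the terms $i\le j-2$ vanish on $\Omega_j$.
\end{proof}

\subsection{A single step}

Define $N^j(V)$ by
\[
{:}V+N^j(V){:}_{D_{j+1}}(\Psi)=-\log\int d\mu_{C_j}(\Psi')\,e^{-{:}V{:}_{D_j}(\Psi+\Psi')},
\]
where the colons denote Wick ordering. It is the sum of all graphs with $n\ge2$ vertices $V$ and lines $C_j$ or $D_{j+1}$ that are connected by their $C_j$ lines and have no line from a vertex to itself. Its restriction to $\Omega_j$ depends only on the restriction of $V$.

We use the tree formula \cite{BK,AR}. Give each vertex its own copy of the fields, and let $\Delta_{ab}^C$ contract copies $a$ and $b$ with covariance $C$. The term of order $n$ in $N^j(V)$ is
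\begin{equation}\label{treeformula}
\frac{(-1)^{n-1}}{n!}\sum_{\mathcal T}\int dp_{\mathcal T}(z)\prod_{ab\in\mathcal T}\Delta^{C_j}_{ab}\;
\exp\Big(\sum_{a<b}\big(z_{ab}\Delta_{ab}^{C_j}+\Delta_{ab}^{D_{j+1}}\big)\Big)\prod_aV(\Psi_a),
\end{equation}
evaluated at $\Psi_a=\Psi$. Here $\mathcal T$ runs over trees on $n$ vertices, and $p_{\mathcal T}$ is a probability measure on positive semidefinite matrices with unit diagonal.

For $j=0$ we also need the determinant bound of \cite{PS}. If $\check C$ is the free covariance in position space and $a_i,b_j$ are unit vectors, then $|\det(\langle a_i,b_j\rangle\check C(x_i-y_j))_{i,j\le r}|\le{\rm const}^r$, uniformly in $\beta$ and $L$.

\begin{lemma}\label{tree}
There are $A\ge1$, independent of $M$, and $h=h(M)\ge 1$ with the following property. Set $[V]_p=\sum_m(Ah)^m|V_m|_{j,p}$. Let $N$ be the part of $N^j(V)$ with $n$ vertices that have more than $m_0\ge0$ legs in total. Then
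\[
\sum_{m\ge2}h^m|N_m|_{j,p}\le2^{-m_0}C^n[V]_1^{n-2}\times
\begin{cases}[V]_1^2,&p=1,\\ [V]_1[V]_3,&p=3,\\ [V]_1[V]_5+[V]_3^2,&p=5.\end{cases}
\]
The corresponding multilinear bounds hold when the vertices are different.
\end{lemma}

\begin{proof}
Insert $1=\sum\zeta_s$ on every leg in \eqref{treeformula}, and represent each kernel on each tuple by a measure. The tree lines are bounded by \eqref{line}. They join these measures into one measure on the external positions, and the weights multiply. The sector at one end of a line determines that at the other end up to $O(1)$ choices.

The other $r$ contractions form a determinant. Its entries are those of $(z_{ab}-\delta_{ab})C_j+(1-\delta_{ab})D_{j+1}$, with sector cutoffs. This is a sum of four Gram matrices, whose vectors have squared norm $O(l^3)$ by \eqref{line}. So the determinant is at most $(Cl^3)^r$. For $j=0$, $C_0$ differs from the free covariance by a bounded Gram matrix. The same bound then follows from \cite{PS} and Laplace's expansion of the determinant of a sum.

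Fix the sectors of $p$ external legs. Orient each tree line away from the side that contains an odd number of them. At each vertex $a$, the number $p_a$ of fixed external legs and incoming lines is then odd, and $\sum(p_a-1)=p-1$. Summing sectors against the orientation gives $\prod|V_{m_a}|_{j,p_a}$. Since $2r=\sum m_a-m-2(n-1)$, the exponent of $l$ is
\begin{equation}\label{power}
-\sum_a\frac{3m_a-p_a-9}2-2(n-1)+3r=\frac{10-3m}2+\sum_a\frac{p_a-1}2 .
\end{equation}
This cancels the power of $l$ in the definition of $|N_m|_{j,p}$.

At a vertex of degree $d_a$ in the tree, there are at most $m_a^{d_a}\le d_a!\,e^{m_a}$ choices of tree legs, and $\sum_{\mathcal T}\prod d_a!\le C^nn!$. Each other leg is external or in the determinant. This costs a factor $C_1h+C_2$, where $C_1$ comes from the $\zeta_s$ and is independent of $M$. Take $h\ge C_2$ and $A=2e(C_1+1)$. The factor $2$ in $A$ supplies $2^{-m_0}$.
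\end{proof}

The series for the constant term converges in the same way, with an additional factor that depends on $\beta$, $L$ and $j$. Replace $V$ by $zV$. The integral defining $N^j$ is entire in $z$, and agrees with the exponential of the convergent series for $|z|\le1$. So for small $[V]_1$ the logarithm exists and is given by the series.

We now fix $M$ so that $C_0AM^{-1/8}\le\frac12$, with $C_0$ the constant in \eqref{refine}. Then
\begin{equation}\label{contract}
(Ah)^m|F|_{j+1,p}\le\tfrac12h^m|F|_{j,p}\qquad\text{for $m$--legged $F$, if }m+p\ge9 .
\end{equation}

We also need a bound for single graphs. Fix the sectors of some external legs. For an ordering of the vertices, let $d_a$ now be the number of legs of $a$ that are fixed or joined to earlier vertices. The ordering is \emph{allowed} if all $d_a\ge1$. Since the graph is connected, any allowed partial ordering can be completed.

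\begin{lemma}\label{graph}
Consider a graph with $m$ external legs, whose vertices have at most $m_0$ legs in total. Choose an allowed ordering and $p_a\in\{1,3,5\}$ with $p_a\le d_a$. Let $\kappa=\sum(p_a-1)/2$. The norm of the graph, summed over the external sectors that are not fixed, is at most
\[
C^{m_0}\,l^{\kappa+(10-3m)/2}\prod_a|V_{m_a}|_{j,p_a}.
\]
There are at most $(Cm_0)^{m_0}$ such graphs.
\end{lemma}

\begin{proof}
Treat a spanning tree of $C_j$ lines as above. Bound each other line by $O(l^3)$ in position space, and keep the restriction that it imposes on the sectors at its ends. Sum over sectors, beginning with the last vertex, and use \eqref{power}. The number of graphs is bounded by counting pairings of the legs and types of the lines.
\end{proof}

For admissible $S$, define $V^j$ by
\[
V_2^j=Q_j,\qquad V_m^{j+1}=V_m^j+N_m^j\quad(m\ge4),\qquad N^j=N^j(V^j),
\]
starting from \eqref{bare} and $V_m^0=0$ for $m\ge6$.

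\section{Regularity}

Call a $4$--tuple of scale $j$ \emph{exceptional} if $j>2j_0$ and two of its transfers are at most $\varphi$. Otherwise it is \emph{regular}.

\begin{proposition}\label{ind}
For small $\la$, every admissible $S$ and $0\le j\le J$,
\begin{gather}
\|V_4^j\|_{j,s}\le\ve_4\ \text{ for regular }s,\qquad\|V_4^j\|_{j,s}\le\la^{-1}\ \text{ for all }s,\label{I1}\\
[V^j]_1\le\ve,\qquad[V^j]_3\le\la^{-2},\qquad[V^j]_5\le\la^{-5}.\label{I2}
\end{gather}
\end{proposition}

The proof is by induction and ends in Section \ref{end}. In each lemma about scale $j$, we assume \eqref{I1} and \eqref{I2} at all scales up to $j$. By Lemma \ref{four}, and because $\varphi$ is negligible, \eqref{I1} implies
\begin{equation}\label{avg}
l\max_{s_1}\sum_{s_2,s_3,s_4}\|V_4^j\|_{j,s}^n\lesssim\ve_4^n\qquad(n=1,2).
\end{equation}

\subsection{The first scales}

Let $j\le2j_0$. As long as $[V^j]_1$ and $[V^j]_3$ are $O(\la)$, Lemma \ref{tree} bounds all norms of $N^j$ by $O(\la^2)$. Monotonicity of the norms then gives
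\[
\max_s\|V_4^j-V_4^0\|_{j,s}\lesssim j\la^2 .
\]
By \eqref{refine} and \eqref{contract}, the kernels with $m\ge6$ contribute $O(j\la^2)$ to each $[V^j]_p$. Lemmas \ref{four} and \ref{lines} show that $[V^j]_1$ and $[V^j]_3$ remain $O(\la)$. This proves the proposition for $j\le2j_0$.

In $N^j_4$, every term other than those with exactly two bare quartic vertices is $O(\la^{2.7})$. Summing over $j<j_0$ gives, uniformly on $\Omega_{j_0}$,
\begin{equation}\label{second}
V_4^{j_0}=V_4^0+\text{one--loop graphs}+O(\la^{2.6}).
\end{equation}
The one--loop graphs have vertices $V_4^0$ and the pair of lines $G\otimes G-D_{j_0}\otimes D_{j_0}$.

\subsection{Reduction to ladders}

A \emph{ladder} is a chain of $n\ge2$ quartic vertices, in which neighbours are joined by two lines and each end carries two external legs. Let $\cL_c^j$ be the sum of the ladders in $N_4^j$ through which the transfer $\bq_c$ flows. Each pair of lines in it is $D_j\otimes D_j-D_{j+1}\otimes D_{j+1}$.

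\begin{lemma}\label{ladder}
For $j\ge1$, we have $N_4^j=\cL^j_1+\cL^j_2+\cL^j_3+\mathcal E^j$, where
\begin{gather}
\|\cL_c^j\|_{j,s}\lesssim\min\{\ve_4^2,\ \la^{-2}(l_j/|\bq_c|)^{1/2}\},\qquad
\|\mathcal E^j\|_{j,s}\le\la^{-7}e^{-j^{3/4}}.\label{lad}
\end{gather}
Moreover, for $0\le j<J$, $|N_2^j|_{j+1,1}\le\nu_{j+1}$.
\end{lemma}

\begin{proof}
With all sectors fixed, each pair of lines in a ladder costs $O(l^{-2}l^3)=O(l)$. Regard the norms of the vertices as a matrix indexed by pairs of sectors. By \eqref{avg}, the Schur test and the Cauchy--Schwarz inequality, a ladder with $n$ vertices has norm at most $(C\ve_4)^n$. Alternatively, bound the first vertex and the rest of the ladder by $O(\la^{-1})$ each. By Lemma \ref{geo}(i), there are $O(l^{-1}(l/|\bq_c|)^{1/2})$ choices of sectors for the first pair of lines. This proves the bound on $\cL_c^j$.

By Lemma \ref{tree}, the terms containing $Q_j$ contribute $O(\nu_j\la^{-2})$ to $\|\mathcal E^j\|_{j,s}$ and $O(\ve\nu_j)$ to $|N_2^j|_{j,1}$. Among the other terms, those with more than $m_0=2j^{3/4}$ legs contribute $O(\la^{-2}e^{-j^{3/4}})$. This includes the long ladders, by the first paragraph. To the remaining graphs we apply Lemma \ref{graph}, with all external sectors fixed. Note that $(Cm_0)^{m_0}l_j\lesssim e^{-j^{3/4}}$.

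The last vertex of an ordering has $d_a=m_a\ge4$. So we can always achieve $\kappa=1$. Together with Lemma \ref{tree}, this gives
\[
|N_2^j|_{j,1}\lesssim\min\{\ve^2,\ \ve\nu_j+\la^{-2}e^{-j^{3/4}}\},
\]
which implies the last assertion.

For $\mathcal E^j$, it suffices to show that every four--legged graph other than a ladder allows $\kappa=2$. Suppose that no ordering does. Then in every allowed ordering, the last vertex has four legs and all others have $d_a\le2$. But
\[
\sum_ad_a=2+\tfrac12\sum_am_a\ge2n+2 .
\]
So all vertices have four legs, and $d_a=2$ for all but the last, in every allowed ordering. Any vertex with an external leg can be put first. Hence there are two such vertices, $a_1$ and $b$, with two external legs each. If $n>2$, any neighbour of $a_1$ can be put second. It is therefore different from $b$ and receives both lines from $a_1$. Repeating this argument shows that the graph is a ladder.
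\end{proof}

\subsection{Variation within a sector}

Regard $V_4^j(k,-k,-k',k')$ as the kernel $\Gamma_j(k,k')$ of an operator on functions of $k$ and of a pair of discrete indices. We use the standard normalization, in which the bare amplitude for a singlet pair is $U$. At zero transfer, the ladder sum is
\begin{equation}\label{BS}
\tilde\Gamma_j:=\Gamma_j+\cL_1^j=\Gamma_j(1+B_jΓ_j)^{-1}=\Gamma_j-\Gamma_jB_j\tilde\Gamma_j .
\end{equation}
The operator $B_j$ is multiplication by $(u_j^2-u_{j+1}^2)G(p)G(-p)$ on the pairs $\psi\psi$ and $\bar\psi\bar\psi$. On the pairs $\bar\psi\psi$ it is multiplication by $\pm(u_j^2-u_{j+1}^2)G(\pm p)^2$. It vanishes on pairs that contain $\eta$ or $\bar\eta$. In all cases $\int_p\zeta_s|B_j|\lesssim l_j$. By charge conservation, the particle--particle and particle--hole blocks decouple.

\begin{lemma}\label{osc}
Let $j\ge j_0$, and let $s,s'$ be sectors of scale $j$ whose angles differ by at least $\varphi^3$ modulo $\pi$. For any $k_0\in s$ and $k_0'\in s'$, the norm $\|\Gamma_j-\Gamma_j(k_0,k_0')\|_{j,s\times s'}$ is negligible.
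\end{lemma}

\begin{proof}
Let $i_0=\lfloor j/4\rfloor$ and $\psi=l_{i_0}^{1/2}\ll\varphi^3$. Let $X$ be the set of momenta whose angle differs from that of $s$ by at least $\psi$ modulo $\pi$. For $i_0\le i\le j$, set
\[
\Theta_i(k,k')=\Gamma_i(k,k')-\Gamma_i(k_0,k'),\qquad a_i=\max_{s''}\|\Theta_i\|_{j,\,s\times(s''\cap X)},
\]
where $s''$ runs over the sectors of scale $i$. The diameter of $s$ is $O(l_j)$, so Lemma \ref{freeze} gives
\[
a_{i_0}\lesssim\la^{-1}(l_j/l_{i_0}^2)^{1/4}\le\la^{-1}M^{-j/8}.
\]
By \eqref{BS},
\[
\Theta_{i+1}=\Theta_i-\Theta_iB_i\tilde\Gamma_i+r_i,
\]
where $r_i$ comes from $\mathcal E^i$ and the ladders in the other two channels. On $s\times X$, their transfers are $\gtrsim\psi$. So by \eqref{lad}, $r_i$ has norm $O(\la^{-2}l_{i_0}^{1/4}+\la^{-7}e^{-i^{3/4}})$ there.

In the middle term, fix the loop momentum $p$, and bound the norm of the product by the product of the norms in $k$ and in $k'$. By \eqref{avg} and \eqref{lad}, the momenta $p\in X$ contribute $O(\ve_4a_i)$. The others lie in $O(\psi/l_i)$ sectors and contribute $O(\psi\la^{-2})$. Since passing to smaller sectors costs no constant,
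\[
a_{i+1}\le(1+C\ve_4)a_i+C\la^{-7}e^{-i_0^{3/4}},\qquad\text{so}\qquad
a_j\lesssim j\la^{-7}\exp\big(C\ve_4j-i_0^{3/4}\big).
\]
Now $\ve_4j\le\ve_4J^{1/4}j^{3/4}\lesssim\la^{0.49}j^{3/4}$, and $j^{3/4}\ge|\log\la|^3$. Hence $a_j$ is negligible. The same argument applies to the second variable.
\end{proof}

\subsection{The flow on the Fermi surface}

Let $k(\theta)\in\Omega_J$ have frequency $\pi T$ and a lattice momentum nearest to $\bk(\theta)$. Set
\[
v_j(\theta,\theta')=\Gamma_j(k(\theta),k(\theta')),
\]
and regard this as the kernel of an operator with respect to $d\sigma$. Call $(\theta,\theta')$ \emph{near} if the angles differ by at most $\varphi^2$ modulo $\pi$, and \emph{far} otherwise. Define
\[
\tn v=\max\Big\{\sup_{\rm far}|v|,\ \la^{30}\sup_{\rm near}|v|\Big\}.
\]
The rows and columns of $v$ have $L^2$ norm $O(\tn v)$. Hence $\tn{vFv'}\lesssim\tn v\,\|F\|\,\tn{v'}$ for every bounded operator $F$ on $L^2$.

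For a multiplication operator $b$, write $\Phi_b(v)=v(1+bv)^{-1}$. Then $\Phi_b\circ\Phi_{b'}=\Phi_{b+b'}$. Let $E$ be the projection onto the pairs $\psi\psi$ and $\bar\psi\bar\psi$.

\begin{lemma}\label{flow}
For $j_0\le j\le J$, we have $\tn{v_{j+1}-\Phi_{b_j}(v_j)}\lesssim\la^{29}$, where $b_j$ is a multiplication operator with
\[
b_j=2\log M\cdot E+O(\nu+l_j^2+T/l_j^2).
\]
\end{lemma}

\begin{proof}
Set $b_j(\theta)=\sum_s\zeta_s(\theta)\int_p\zeta_sB_j\big/\!\int\zeta_s\,d\sigma$. Replacing $G$ by the free propagator causes an error $O(\nu)$. Replacing sums by integrals causes an error $O(T/l_j^2)$. Also $d^2\bk/(2\pi)^2=(1+O(l_j^2))\,de\,d\sigma$. The formula for $b_j$ now follows from
\[
\int\frac{d\omega\,de}{2\pi}\,\frac{u_j^2-u_{j+1}^2}{\omega^2+e^2}=2\log M,\qquad
\int\frac{d\omega\,de}{2\pi}\,\frac{u_j^2-u_{j+1}^2}{(i\omega-e)^2}=0 .
\]

In each loop of \eqref{BS}, insert $\sum\zeta_s(p)$. In the two adjacent vertices, replace $p$ by $k(\theta)$, and average $\theta$ with the probability measure proportional to $\zeta_s\,d\sigma$. This turns $\tilde\Gamma_j$ into $\Phi_{b_j}(v_j)$. By Lemma \ref{osc}, the change in a vertex is negligible, except on an angular set of size $O(\varphi^3)$, where it is $O(\la^{-1})$. So its rows and columns have negligible $L^2$ norm. By \eqref{avg}, the total change in the ladder sum is uniformly negligible. By \eqref{lad}, the other terms of $N_4^j$ are negligible for far angles and bounded for near ones.
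\end{proof}

We next compute the initial value. We identify antisymmetric functions of a pair $(\bk\uparrow,-\bk\downarrow)$ with $L^2(\cF)$, both for $\psi$ and for $\eta$. The operator $|1\rangle\langle1|$ in \eqref{init} acts on the $\psi$ component.

\begin{lemma}\label{initial}
We have $\sup|v_{j_0}|\lesssim\la$. For $U>0$, the particle--particle block is
\begin{equation}\label{init}
v_{j_0}=\la'|1\rangle\langle1|+\la^2X,\qquad\la'=\la(1+o(1)),\qquad\sup|X|\lesssim j_0 .
\end{equation}
As $\la\to0$, $X$ converges in Hilbert--Schmidt norm to an operator $X_0$. On pairs of opposite spin,
\[
X_0=\begin{pmatrix}W&|f\rangle\langle1|\\ |1\rangle\langle f|&0\end{pmatrix}.
\]
On $\psi$--pairs of equal spin, $X_0$ is the restriction of $W$ to odd functions. It is zero otherwise.
\end{lemma}

\begin{proof}
Use \eqref{second}. Each one--loop integral is $O(j_0)$, so the loops with a vertex $g$ are $o(\la^2)$. The particle--particle loop does not depend on the angles, and we include it in $\la'$. For opposite spins, the remaining graph is the crossed one,
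\[
-U^2\int_p\big(G(p)G(p+q)-D_{j_0}(p)D_{j_0}(p+q)\big),\qquad q=k(\theta)+k(\theta').
\]
The amplitude for equal spins follows from its odd part by spin rotation invariance.

Replacing $G$ by the free propagator changes the integral by $O(\nu j_0)$. In each term, one line vanishes on $\Omega_{j_0+1}$ and has Lipschitz constant $O(M^{4j_0})$. Cut off the singularity of the other line at $|i\omega-e|=T^{1/4}$. This shows that passing to $T=0$ and $L=\infty$ costs $O(M^{4j_0}T^{1/4})=o(1)$.

After this, the first term gives $U^2\Pi(\bq)$. By Lemma \ref{geo}(i), as in the proof of \eqref{lad}, the integral of the second is bounded by a constant times
\[
\sum_{i\ge j_0}\min\{1,(l_i/|\bq|)^{1/2}\}.
\]
The same estimate with all scales included gives $\Pi(\bq)\lesssim1+|\log|\bq||$. This is square integrable on $\cF\times\cF$, and dominated convergence finishes the proof.
\end{proof}

Let $\fb_j=\sum_{j_0\le i<j}b_i$ and $\ell=2(j-j_0)\log M\le\log\beta$, for $j_0\le j\le J+1$. By Lemma \ref{flow}, $\fb_j=\ell E+O(1+\nu\ell)$. The next lemma is the only place where $t<t_c$ is used.

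\begin{lemma}\label{ric}
Let $j_0\le j\le J+1$, and assume \eqref{I1} and \eqref{I2} at all scales below $j$. Then $v_j=\Phi_{\fb_j}(y_j)$ with $\tn{y_j-v_{j_0}}\le\la^{20}$, and $\tn{v_j}\lesssim\la j_0^2$.
\end{lemma}

\begin{proof}
Write $\fb=\fb_j$. We first bound $\Phi_\fb(y)$ for any $y$ that respects the two blocks and obeys $\tn{y-v_{j_0}}\le\la^{20}$. If $\la\|\fb\|$ is small, a Neumann series gives $\tn{\Phi_\fb(y)}\lesssim\la$. This always applies in the particle--hole block, where $\|\fb\|\lesssim\la^{-0.4}$.

It remains to treat the particle--particle block with $\ell\gtrsim1/\la$, so that $\fb=\ell(E+o(1))$. Let $U>0$. Write $y$ in the form \eqref{init}, now with $\tn X\lesssim j_0$. Then
\begin{gather*}
(1+\fb y)^{-1}=(1+Y)^{-1}R,\qquad Y=\la^2R\,\fb X,\\
R=\big(1+\la'\fb|1\rangle\langle1|\big)^{-1}=1-\frac{\la'\fb|1\rangle\langle1|}{1+\la'\langle1,\fb1\rangle}.
\end{gather*}
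The kernel of $R-1$ is bounded, and $\tn Y\lesssim j_0$. Extend $P$ by the identity to the other components. Then $R\fb=\ell PE+o(\ell)+O(1/\la)$, so that in operator norm
\begin{equation}\label{Y}
Y=\tau PEX_0+o(1),\qquad\tau=\la^2\ell\in[0,t].
\end{equation}
The operator $1+\tau PEX_0$ is block triangular. Its diagonal blocks are $1$ and $1+\tau PW$, the latter possibly restricted to odd functions. Since $PW$ and $PWP$ have the same nonzero spectrum and $t<t_c$, it has a uniformly bounded inverse. So does $1+Y$. The identity
\[
(1+Y)^{-1}=1-Y+Y(1+Y)^{-1}Y
\]
gives $\tn{(1+Y)^{-1}-1}\lesssim j_0^2$. Hence $\tn{\Phi_\fb(y)}\lesssim\la j_0^2$.

For $U<0$, \eqref{second} gives $y=\la X$. The limit $X_0$ has $-|1\rangle\langle1|$ in place of $W$. The same argument applies with $R=P=1$, $Y=\la\fb X$ and $\tau=\la\ell\le t<1/\sigma(\cF)$.

We construct $y_j$ inductively, starting from $y_{j_0}=v_{j_0}$. Now let $\fb=\fb_{j+1}$. By Lemma \ref{flow}, $v_{j+1}=\Phi_\fb(y_j)+r$ with $\tn r\lesssim\la^{29}$. Then
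\[
1-\fb v_{j+1}=(1+\fb y_j)^{-1}-\fb r,\qquad\tn{\fb y_j}\lesssim\la^{-1},\qquad\tn{\fb r}\lesssim\la^{27}.
\]
So $y_{j+1}=\Phi_{-\fb}(v_{j+1})$ exists, and
\[
y_{j+1}-y_j=(1+y_j\fb)\,r\,(1-\fb v_{j+1})^{-1}
\]
has norm $O(\la^{27})$. There are $O(\la^{-2})$ steps.
\end{proof}

\subsection{End of the induction}\label{end}

Let $2j_0<j\le J$, and assume \eqref{I1} and \eqref{I2} below $j$.

\medskip\noindent{\bf Four legs.}
By Lemma \ref{ladder}, each step after $j_0$ changes $V_4$ by $O(\ve_4^2)$ on every tuple. So $\|V_4^j\|_{j,s}\lesssim\la+J\ve_4^2\ll\la^{-1}$. Now let $s$ be regular.

\emph{Case 1: all transfers exceed $\varphi^2$.} By \eqref{lad}, all changes after scale $j_0$ are negligible on $s$. So $\|V_4^j\|_{j,s}\lesssim\la$.

\emph{Case 2: one transfer, say $\bq_1$, is at most $\varphi^2$.} The other two exceed $\varphi$, and $s$ is not Umklapp. By Lemma \ref{geo}(ii), $|k_1+k_2|\lesssim l_j^2/\varphi$ throughout $s$. Put $i=j-j_0$. We make three replacements.
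\begin{itemize}
\item[$\circ$] Replacing $V_4^j$ by $V_4^i$ costs $O(j_0\ve_4^2)$.
\item[$\circ$] The tuple $s$ is contained in a tuple of scale $i$ of the form $(s',-s',-s'',s'')$. By Lemma \ref{freeze}, replacing $V_4^i$ by its value $\Gamma_i$ at zero transfer costs $O(\la^{-1}(M^{-2j_0}/\varphi)^{1/4})$. This is negligible.
\item[$\circ$] By Lemma \ref{osc}, $\Gamma_i$ differs negligibly on $s'\times s''$ from a constant $v_i(\theta,\theta')$, with $(\theta,\theta')$ far.
\end{itemize}
Lemma \ref{ric} now gives $\|V_4^j\|_{j,s}\lesssim\la j_0^2+j_0\ve_4^2\ll\ve_4$. This proves \eqref{I1}.

\medskip\noindent{\bf Six legs.}
Let $j_0\le i<j$. We claim that the degenerate tuples contribute $O(\ve_4^3+\nu_i)$ to $|N_6^i|_{i,1}$.

By Lemma \ref{tree}, the terms containing $Q_i$ are $O(\nu_i)$. Those made only of $n\ge3$ quartic vertices are $O(\ve_4^3)$. By Lemma \ref{six}(iii), the term with two quartic vertices contributes $O(\varphi^{1/2}\la^{-2})$, which is negligible.

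All remaining graphs have a vertex with at least six legs. Those with more than $m_0=15|\log\la|$ legs in total add up to $O(\la^{10})$. To the others we apply Lemma \ref{graph}, putting first the vertex that carries $s_1$. If all external legs are on this vertex, the last vertex allows $\kappa=1$. Otherwise, fix also the sector of one external leg on another vertex. By Lemma \ref{six}(ii), there are $O(\varphi/l_i)$ choices for it. Now
\[
\sum_ad_a=\tfrac12\sum_am_a-1\ge2n,
\]
and the first vertex has $d_a=1$. So some $d_a\ge3$, and again we can take $\kappa=1$. These graphs therefore contribute $O((Cm_0)^{m_0}\varphi\la^{-2})$, which is negligible. This proves the claim.

To pass from scale $i$ to scale $j$, use \eqref{refine} for the degenerate tuples and for $i<j_0$. For the other tuples, Lemma \ref{six}(i) gains a factor $M^{i-j}\varphi^{-2}$. Thus
\[
|V_6^j|_{j,1}\lesssim j_0\ve^2+J\ve_4^3+\nu+\ve^2\sum_{i<j}\min\{1,M^{i-j}\varphi^{-2}\}\lesssim\la^{0.97}.
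\]

\medskip\noindent{\bf The other norms.}
By \eqref{contract} and Lemma \ref{tree}, the kernels with $m+p\ge9$ contribute $O(\ve^2)$ to $[V^j]_1$, $O(\ve\la^{-2})$ to $[V^j]_3$ and $O(\ve\la^{-5}+\la^{-4})$ to $[V^j]_5$. The remaining contributions are $O(\nu_j+\ve_4+\la^{0.97})$ for $p=1$ and $O(\la^{-1})$ for $p=3$. This gives \eqref{I2} and completes the proof of Proposition \ref{ind}. \qed

\subsection{Proof of Theorem \ref{main}}

Consider the map $S\mapsto(N_2^{i-1}|_{\Omega_i})_{1\le i\le J}$. It preserves the required symmetries, because $N^j$ is defined without reference to sectors. It does not depend on $f$, because $\eta$ does not propagate. By Lemma \ref{ladder}, it maps the admissible set to itself. It is continuous, because all series converge uniformly. By Brouwer's theorem it has a fixed point. Let $K$ and $G$ belong to this fixed point, and let $\rho$ be the density per spin of the covariance $G$. We have $|S_i|_{i,1}\lesssim\la^2$ for $i\le2j_0$, so \eqref{Kbound} with $j=0$ gives $\sup|K|\lesssim\la^2$.

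The function $\Sigma$ involves finitely many modes. Moving it into the covariance, we see that $H$, with sources, is represented by the covariance $G=D_0$ and the interaction ${:}V^0-\Sigma{:}_G$. The term $-U\rho$ supplies the Wick ordering. The quadratic terms $u_{i+1}\hat S_i$ with $i>j$ are supported where $C_j=0$, so they pass through step $j$ unchanged. By induction and the fixed point property, the effective interaction before step $j$ is, on $\Omega_j$ and up to a constant,
\[
{:}V^j-\sum_{i>j}u_{i+1}\hat S_i{:}_{D_j}.
\]
Since $D_{J+1}=0$, the connected amputated Green functions on $\Omega_J$ are generated by $V^J+N^J$.

The quadratic kernel of $V^J+N^J$ is $O(\nu l_J^2)=O(\nu T)$. So the two--point function on $\Omega_J$ is $G+O(\nu T)G^2$. With $|\Sigma|\lesssim\nu|\omega|$, this proves the first assertion.

The $\eta$--block of $v_{J+1}$ is the constant kernel $-g^2\chi_f$. Let $U>0$. By Lemma \ref{ric} and \eqref{Y}, with $\tau\to t$, it equals $\la^2$ times the $\eta$--block of $X_0(1+tPEX_0)^{-1}$, up to $o(\la^2)$. That block is the constant kernel
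\[
-t\big\langle f,(1+tPW)^{-1}Pf\big\rangle=-t\big\langle Pf,(1+tPWP)^{-1}Pf\big\rangle .
\]
Since $g=\la^2$ and $\log\beta=t/\la^2$, this is \eqref{result}. For $U<0$, the same computation gives $\langle f,(1-t|1\rangle\langle1|)^{-1}f\rangle$, which is the stated limit. \qed

\section{Singularities}

In this section we prove Theorem \ref{dwave}. A shift by $(\pi,\pi)$ changes the signs of $e$ and $\mu$ and leaves $W$ invariant. So we take $\mu=-m<0$, and set $\Lambda=\log(1/m)$.

\subsection{Preparations}

With $x=(k_1+k_2)/2$ and $y=(k_1-k_2)/2$, we have $e=m-2\cos x\cos y$. Integration over $\cB$ is the same as integration of $dx\,dy$ over $[0,2\pi]^2$. The curve $\cF$ lies in $|x|,|y|<\pi/2$. The signs of $x$ and $y$ divide it into four arcs, one for each corner of the square $|k_1|+|k_2|=\pi$. On each arc,
\[
d\sigma=\frac{dx}{4\pi^2\cos x\,|\sin y|},
\]
and the total measure is $\Lambda/(4\pi^2)+O(1)$. Parametrize each arc by its normalized measure $a\in(0,1)$, starting at $x=0$. For fixed $a$,
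\begin{equation}\label{param}
\cos x=m^{a+o(1)},\qquad\cos y=m^{1-a+o(1)} .
\end{equation}

\subsection{The particle--hole bubble}

\begin{lemma}\label{bubble}
As $m\to0$, $\Lambda^{-2}\Pi(\bk+\bk')$ converges in $L^2(da\,da')$. The limit is $\pi^{-2}\min(a,a')\,(1-\max(a,a'))$ if the two arcs are adjacent, and zero otherwise.
\end{lemma}

\begin{proof}
Fix $a\ne a'$, and let $\alpha_1=\min(a,a')$ and $\alpha_2=1-\max(a,a')$. By \eqref{param},
\[
e':=e(\bp+\bk+\bk')=m\mp2\cos(x+\delta_1)\cos(y+\delta_2),\qquad|\delta_i|=m^{\alpha_i+o(1)},
\]
where $(x,y)$ are now the coordinates of $\bp$. The lower sign belongs to adjacent arcs. As $\alpha_1+\alpha_2<1$, we have $m\ll|\delta_1\delta_2|$. Fix a large number $N$ and split the integral for $\Pi$ into three regions.
\begin{itemize}
\item[$\circ$] Let $|\cos x|>N|\delta_1|$ and $|\cos y|>N|\delta_2|$. Then $e'=\pm e\,(1+O(1/N))$. For the upper sign, the integrand vanishes. For the lower sign, it is $(1+O(1/N))/|4\cos x\cos y|$. This contributes $\pi^{-2}\alpha_1\alpha_2\Lambda^2(1+O(1/N)+o(1))$.
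\item[$\circ$] Let exactly one of these inequalities fail, say the first. One of $|\cos x|$ and $|\cos(x+\delta_1)|$ is $\gtrsim|\delta_1|$, so $|e|+|e'|\gtrsim|\delta_1\cos y|$. This contributes $O(N\Lambda)$.
\item[$\circ$] Let both fail. Scale the two variables by $\delta_1$ and $\delta_2$. Then $e/(\delta_1\delta_2)$ and $e'/(\delta_1\delta_2)$ converge in $C^1$ to $\pm2\xi\xi'$ and $\pm2(\xi+1)(\xi'+1)$. Their common zeros are transversal, so the contribution is bounded for fixed $N$.
\end{itemize}
Letting $m\to0$ and then $N\to\infty$ proves pointwise convergence.

The set $\{|e|\le\delta\}$ has area $O(\delta\Lambda)$ for all $\delta>0$. So the region $|e|+|e'|\ge m^{30}$ contributes $O(\Lambda^2)$ to $\Pi$, uniformly. By dominated convergence, it suffices to show that the rest tends to zero in $L^2$. It is at most a constant times the sum, over dyadic $\delta\le m^{30}$, of
\[
F_\delta(\bq)=\delta^{-1}\,{\rm area}\{\bp:|e(\bp)|\le\delta,\ |e(\bp+\bq)|\le\delta\}.
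\]
We have $F_\delta\lesssim\Lambda$ and $\int F_\delta\lesssim\delta\Lambda^2$. So $Z=\{F_\delta>\delta^{1/2}\}$ has area $|Z|\lesssim\delta^{1/2}\Lambda^2$.

On $\cF$ we have $|\nabla e|^2\gtrsim m$, and the curvature is $m(1-\cos k_1\cos k_2)|\nabla e|^{-3}\gtrsim m$. So the pairs $(\bk,\bk')$ whose tangents make an angle less than $\psi$ have measure $O(m^{-2}\psi)$. On the other pairs, the distribution of $\bk+\bk'$ has density $O(1/(m\psi))$. Taking $\psi=|Z|^{1/2}$, we see that $\{\bk+\bk'\in Z\}$ has measure $O(m^{-2}|Z|^{1/2})$. Hence the squared $L^2$ norm of $F_\delta(\bk+\bk')$ is $O(m^{-3}\delta^{1/4})$, and the sum of the norms tends to zero.
\end{proof}

\subsection{The lowest eigenvalue}

The kernel $\min(a,a')(1-\max(a,a'))$ is the Green function $\mathcal G$ of $-d^2/da^2$ on $(0,1)$ with Dirichlet conditions. Its eigenvalues are $(n\pi)^{-2}$, with eigenfunctions $\sin n\pi a$. Let $\mathcal A$ be the adjacency matrix of the cycle of four arcs. Its eigenvalues are $2,0,0,-2$. By Lemma \ref{bubble}, after a unitary identification,
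\[
\Lambda^{-3}W\to(4\pi^4)^{-1}\mathcal A\otimes\mathcal G
\]
in norm. The lowest eigenvalue of the limit is $-1/(2\pi^6)$. It is simple, with eigenfunction ${\rm sgn}(xy)\sin\pi a$.

This function is orthogonal to the constants. Hence for small $m$ the lowest eigenvalue of $PWP$ is simple and has the stated asymptotics, and its eigenfunction converges to ${\rm sgn}(xy)\sin\pi a$. By simplicity, the eigenfunction transforms under a character of the point group, which must be that of the limit. Since $4xy=k_1^2-k_2^2$, this is the $d_{x^2-y^2}$ character.

Finally, $\cos k_1-\cos k_2=-2\sin x\sin y$ converges to $-2\,{\rm sgn}(xy)$ on the arcs. So its scalar product with the eigenfunction is nonzero. Functions in the other representations are orthogonal to the eigenfunction. The spectral theorem completes the proof of Theorem \ref{dwave}. \qed

\section{Interpretation}

In the repulsive model, the on--site pair susceptibility is $o(\log\beta)$, because $P1=0$. The amplitudes for forward scattering remain $O(U)$ outside a negligible set of angles, by the proof of Lemma \ref{ric}. Near the Van Hove filling, the $d$--wave susceptibility exceeds its free value by an arbitrarily large factor when $t$ is close to $t_c$ and $U$ is small. This is the sense in which $e^{-t_c/U^2}$ is the temperature of the instability.

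Three questions remain open.

First, we take $U\to0$ before $t\uparrow t_c$. We say nothing about the critical window, or about the Kosterlitz--Thouless phase that is expected below it.

Second, the counterterm changes the band function by $O(U^2)$ and depends on $\beta$ and $L$. Removing it is an inversion problem, as in \cite{FST4}. Our sector estimates use the curvature of the interacting Fermi surface at all scales, and we have not shown that this curvature survives when the bare band is prescribed.

Third, $\mu$ is fixed as $U\to0$, so the Van Hove filling itself is not covered. The following remark is heuristic. Theorem \ref{dwave} places the instability at $\log\beta\approx2\pi^6U^{-2}\Lambda^{-3}$. If this is extrapolated to $|\mu|\approx T$, it gives $U\log^2\beta$ of order one. This is the scale up to which the half--filled model was constructed in \cite{AMR}. There the pairing and magnetic channels are expected to compete, and a single ladder sum should no longer suffice.

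\end{document}
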